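\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathscr L}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Em}{E_{\min}}
\newcommand{\rD}{\overline{\operatorname{ran}\D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\arcosh}{\operatorname{arcosh}}

\title{Absence of embedded eigenvalues for BGK waves\\ of arbitrary period}
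\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional Vlasov--Poisson system linearised at a periodic Bernstein--Greene--Kruskal (BGK) wave with one trapped region. Had\v zi\'c and Moreno excluded non-zero embedded eigenvalues when the spatial period is small and the period of the trapped orbits is monotone in the energy. We remove both restrictions, and the monotonicity assumptions on the equation of state, for two classes of waves. The first consists of real-analytic waves. In the second, the potential is analytic near its minimum and the equation of state has an algebraic singularity at the separatrix, as in Schamel's model.

For decreasing equations of state in these classes, the spectrum is absolutely continuous apart from the kernel, and the electric field of every finite-energy perturbation converges uniformly. The proof is a unique continuation argument that starts at the hyperbolic point, where the resonant orbits accumulate.
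\end{abstract}

\tableofcontents

\section{Introduction}

The Vlasov--Poisson system describes collisionless electrons moving through a fixed ion background. In one dimension it has many periodic, inhomogeneous steady states, the BGK waves~\cite{BGK}. The spectrum of the linearisation at such a wave contains the whole imaginary axis. A non-zero eigenvalue on that axis is an oscillation that is never damped, so excluding such eigenvalues is the first step towards Landau damping. As far as we know, this has been done only in perturbative regimes: small spatial period~\cite{D1,HM} or small amplitude~\cite{GL,BGHP}. We give an argument that uses no small parameter.

We keep the normalisation of Had\v zi\'c and Moreno~\cite{HM}. With $\T=\R/\Z$, the system is
\begin{equation}\label{VP}
\pa_tf+v\pa_xf+\pa_x\varphi\,\pa_vf=0,\qquad -\pa_x^2\varphi=\rho_+(x)-\eps\int_\R f\,dv,\qquad (x,v)\in\T\times\R .
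\end{equation}
The number $\eps$ is the spatial period before rescaling. In this paper it is an \emph{arbitrary} positive number.

\subsection{Steady states}

The steady states are
\[
f_0=\mu(\eps^2E),\qquad E(x,v)=\tfrac12v^2-\varphi_0(x).
\]
We prescribe $\mu$ and $\varphi_0$ and read off $\rho_+$ from the Poisson equation. The sign of $\rho_+$ plays no role below. We assume:
\begin{enumerate}
\item[($\varphi1$)] $\varphi_0\in C^3(\T)$ is real-analytic near $0$, and $\varphi_0(0)=0$. Its only critical points are $0$ and $x_0\in(0,1)$, and $\varphi_0''(0)>0>\varphi_0''(x_0)$.
\end{enumerate}
Put $\Em=-\varphi_0(x_0)$. Orbits of $\dot x=v$, $\dot v=\varphi_0'(x)$ with energy $E\in(\Em,0)$ are trapped between turning points $x_-(E)<x_+(E)$. Orbits with $E>0$ wind around the torus, and for these we set $x_-=0$, $x_+=1$. Let $T(E)$ be the period of the orbit. It is $C^2$ on $(\Em,0)\cup(0,\infty)$, has a positive limit at $\Em$, tends to $\infty$ at $E=0$, and satisfies $T'<0$ on $(0,\infty)$. We assume:
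\begin{enumerate}
\item[($\varphi2$)] The zeros of $T'$ in $(\Em,0)$ are isolated.
\item[($\mu1$)] $\mu$ is continuous on $I=[\eps^2\Em,\infty)$, is $C^2$ on $I\setminus\{0\}$, and tends to $0$ at infinity. Moreover $\int_1^\infty|\mu'(e)|\sqrt e\,de<\infty$, and $|\mu'(e)|+|e\mu''(e)|\le C|e|^{-1/2}$ near $e=0$.
\item[($\mu2$)] $\mu'$ and $\mu''$ have no common zero in $I\setminus\{0\}$.
\end{enumerate}
Finally, we assume \emph{one} of the following.
\begin{enumerate}
\item[(A)] (\emph{Analytic waves}) $\varphi_0$ is real-analytic on $\T$, and $\mu$ is real-analytic near $[\eps^2\Em,0]$.
\item[(S)] (\emph{Singular waves}) There are $\gamma\ge-\frac12$, $\eta>0$, $c_1\ne0$ and a polynomial $\mathcal P$ such that
\[
\mu'(e)=\mathcal P(e)+c_1e^\gamma\mathbf 1_{\{e>0\}}+O(|e|^{\gamma+\eta})\qquad\text{as }e\to0 .
\]
\end{enumerate}
Under (A) the function $T$ is analytic and unbounded, so ($\varphi2$) is automatic.

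\emph{Examples.} With any analytic potential satisfying ($\varphi1$), case (A) contains the Boltzmannian states $\exp(-\beta e)$, the polytropes $(e^{2k+1}-e_0^{2k+1})^{-1}$ with $e_0<\eps^2\Em$, and the non-monotone profiles $(1+e^{2k})^{-1}$. Case (S) contains the Schamel-type profiles~\cite{Sch}
\[
\mu(e)=\exp(\beta e-\alpha^2)\quad(e\le0),\qquad \mu(e)=\exp\big(-(\sqrt e+\alpha)^2\big)\quad(e>0),\qquad\beta>0,
\]
with $\gamma=-\frac12$ if $\alpha>0$ and $\gamma=0$ if $\alpha=0$. These are all the families of profiles listed in~\cite[Section 1.1]{HM}. Condition (S) also holds whenever $\mu$ is smooth up to $0$ from each side but not smooth across $0$.

\subsection{Linearisation}

Write $m(E)=\eps^2\mu'(\eps^2E)$ and $\D=v\pa_x+\varphi_0'\pa_v$. The linearised system is $\pa_tf+\LL f=0$, where
\[
\LL f=\D f+m(E)\,v\,F_f,\qquad F_f=\pa_x\varphi_f,\qquad \pa_x^2\varphi_f=\eps\int f\,dv .
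\]
We work in the complex Hilbert space
\[
\HH=\Big\{f:\ \|f\|^2=\iint\frac{|f|^2}{|m(E)|}\,dx\,dv<\infty,\quad\iint f\,dx\,dv=0\Big\}.
\]
The operator $\D$ is skew-adjoint on $\{f\in\HH:\D f\in\HH\}$. By ($\mu1$) we have $\iint|m|(1+v^2)\,dx\,dv<\infty$. Hence $f$ and $vf$ are integrable, and
\[
|F_f(x)-F_f(x')|^2\le\eps^2\|f\|^2\int_{x}^{x'}\!\!\int|m|\,dv\,dx\qquad(x<x').
\]
It follows that $f\mapsto F_f$ is compact from $\HH$ to $C(\T)$, and that $\LL-\D$ is compact on $\HH$.

Suppose now that $\mu'<0$ on $I\setminus\{0\}$. Put $Lf=f+m\varphi_f$, with the constant in $\varphi_f$ chosen so that $Lf\in\HH$. Then $\LL=\D L$, and
\[
(f,g)_L:=(f,Lg)_\HH=(f,g)_\HH+\eps^{-1}\int_\T F_f\overline{F_g}\,dx
\]
is an equivalent inner product for every $\eps$. In this inner product $\LL$ is skew-adjoint, and the orthogonal complement of $\ker\LL$ is $\rD$. We write $\Pi$ for the orthogonal projection onto $\ker\LL$.

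\subsection{Main results}

\begin{theorem}[Absence of embedded eigenvalues]\label{main}
Let $\eps>0$ be arbitrary. Assume $(\varphi1)$, $(\varphi2)$, $(\mu1)$, $(\mu2)$, and either {\rm(A)} or {\rm(S)}. Then $\LL$ has no eigenvalue in $i\R\setminus\{0\}$.
\end{theorem}

\begin{corollary}[Landau damping]\label{cor}
Assume in addition that $\mu'<0$ on $I\setminus\{0\}$. Then the restriction of $\LL$ to $\rD$ has purely absolutely continuous spectrum. For every $f_{\rm in}\in\HH$, the solution $f(t)=e^{-t\LL}f_{\rm in}$ satisfies
\[
\lim_{t\to\pm\infty}\|\pa_x\varphi_{f(t)}-\pa_x\varphi_{\Pi f_{\rm in}}\|_{L^\infty(\T)}=0 .
\]
In particular, the field tends to zero uniformly if $f_{\rm in}\in\rD$.
\end{corollary}

The closest earlier result is the main theorem of~\cite{HM}, which builds on~\cite{HRSS}. It requires that $\eps$ be small, that $T'>0$ on $[\Em,0)$, and that $\mu$ be monotone on each side of $0$ and decreasing on the right. For decreasing $\mu$ it yields decay of the field in time average. Theorem~\ref{main} needs none of these three hypotheses.

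Despr\'es proved uniform decay of the field for Boltzmannian states of small period~\cite{D1}, and later constructed wave operators by trace class methods~\cite{D2}. Weder~\cite{We} developed a stationary scattering theory for two species, with decreasing equations of state, even potentials and monotone period functions. He proves decay of the field for data in the absolutely continuous subspace. For one species and under our hypotheses, Corollary~\ref{cor} shows that this subspace is all of $\rD$.

For constant ion density, Guo and Lin~\cite{GL} constructed stable waves of small amplitude. Bian, Grenier, Huang and Pausader~\cite{BGHP} determined the stability of generic small waves. Results at large amplitude are known for the HMF model~\cite{FHR,BGHP2}, where the potential has a single Fourier mode.

\begin{remark}
Theorem~\ref{main} trades smallness for structure, so it does not contain the theorem of~\cite{HM}, which allows any $\varphi_0\in C^3$ and $\mu\in C^2$. We do not know whether a smooth, non-analytic wave with $\mu'<0$ can have a non-zero embedded eigenvalue when $\eps$ is large. We do not treat multi-branched equations of state. For non-monotone $\mu$ we make no claim about eigenvalues off the imaginary axis.
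\end{remark}

\subsection{Proof strategy}

Suppose that $i\om$ is an eigenvalue. Call an orbit resonant if $\om T(E)\in2\pi\Z$. As observed in~\cite{HRSS,HM}, one Fourier coefficient of the potential must vanish on each resonant orbit. In those papers this is used to remove boundary terms from an energy estimate. Here it is the main source of information, because infinitely many resonant orbits accumulate at the separatrix. The argument has three parts.

\emph{1. Gaining orders at the hyperbolic point.} Suppose that the field is holomorphic up to an error $O(|x|^N)$. Then the relevant Fourier coefficient is holomorphic in $E$ up to a small error. Its zeros accumulate at $E=0$, so it must itself be small. Amp\`ere's law then improves $N$ to $N+1$, with a constant independent of $N$.

\emph{2. Matching at the turning points.} In case (A), the iteration shows that near the separatrix the eigenfunction matches the solution of the same equation along orbits with imaginary velocity. In case (S), either the field vanishes near $0$, or the singularity of $\mu$ produces a term that violates the resonance conditions.

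\emph{3. A Liouville argument in the energy.} The resonance conditions remove the poles of the eigenfunction in the complex $E$-plane, and the matching removes its cut. Its even part is then a bounded entire function of $E$, which forces the field to vanish.

The general pattern, an improvement to infinite order followed by unique continuation, is familiar from Schr\"odinger operators~\cite{FH}. Analytic regularity at radial points, in a different setting, is studied in~\cite{GZ}. We use no result from these two papers. Working with Amp\`ere's law follows~\cite{D1}. The passage from Theorem~\ref{main} to Corollary~\ref{cor} follows Agmon's method~\cite{Ag}, with H\"older estimates in the spirit of~\cite{We}.

\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{S2} describes the flow near the hyperbolic point. Section~\ref{S3} proves Theorem~\ref{main} and Corollary~\ref{cor}. Appendix~\ref{AA} proves the expansions of the travel time, and Appendix~\ref{AB} contains the limiting absorption principle.

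\section{The characteristic flow near the hyperbolic point}\label{S2}

Fix $\om>0$. For $x_-(E)\le x\le x_+(E)$ put
\[
V(x,E)=\sqrt{2(E+\varphi_0(x))},\qquad\tau(x,E)=\int_{x_0}^x\frac{dx'}{V(x',E)},\qquad\tau_\pm(E)=\tau(x_\pm(E),E).
\]
Thus $T=\tau_+-\tau_-$ for $E>0$, and $T=2(\tau_+-\tau_-)$ for $E<0$. An energy is \emph{resonant} if $\sin(\om T(E)/2)=0$. By ($\varphi2$) there are only countably many resonant energies.

Let $Y=\sqrt{2\varphi_0(x_0)}$. Define an increasing map $X:(-Y,Y)\to(x_0-1,x_0)$ by $\varphi_0(X(y))=y^2/2$, and set
\[
a=X',\qquad a_0=a(0),\qquad\kappa=\om a_0,\qquad\xi=\sqrt{2|E|}.
\]
The function $a$ is positive and analytic near $0$. In case (A) it is analytic on $(-Y,Y)$. We use $y$ as a coordinate on $\T\setminus\{x_0\}$; for $y<0$, the function $\tau$ is evaluated at $1+X(y)$. In this coordinate $V=\sqrt{y^2+2E}$, and for $E<0$ the turning points $x_\mp$ are $y=\pm\xi$. For $E>0$ we also put $\tau_0(y,E)=\int_0^ya\,dy'/V$.

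Given $r>0$, let $\W$ be the Banach algebra of series
\[
w(y,E)=\sum_{j\ge0}w_j(y)\Big(\frac{2E}{y^2}\Big)^j,\qquad\xi\le y\le r,\qquad\|w\|_\W=\sum_j\sup_{0<y\le r}|w_j(y)|<\infty .
\]

\begin{lemma}\label{time}
The following hold for all sufficiently small $r$ and $0<\xi\le r$.
\begin{enumerate}
\item[(a)] For either sign of $E$, the functions $\xi\pa_\xi\tau_\pm$ and $(\xi\pa_\xi)^2\tau_\pm$ are bounded, and $-\xi\pa_\xi T\ge a_0$. For $E>0$, the function $\xi\pa_\xi\tau(x,E)$ is bounded uniformly in $x$.
\item[(b)] We have $\log\frac{y+V}{2y}\in\W$. There are $\beta_\pm\in\R$ such that
\[
\om\tau(X(y),E)-\beta_--\kappa\log(y+V),\qquad\om\tau(1+X(-y),E)-\beta_++\kappa\log(y+V)
\]
belong to $y\W$, and are $O(\xi)$ when $E>0$ and $0\le y\le\xi$. In particular, $e^{\pm i\om\tau}\in\W$ on each side of the hyperbolic point.
\item[(c)] For $E>0$ and $|y|\le\xi$, we have $e^{\pm i\om\tau_0(y,E)}=\sum_j\lambda_j^\pm(\xi)(y/\xi)^j$, with $\sum_j\sup_\xi|\lambda^\pm_j|<\infty$.
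\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{AA}. We now fix $r$, and put $\delta=r^2/2$ and $D_r=\{y\in\mathbb C:|y|<r\}$. We choose $r$ so that:
\begin{itemize}
\item Lemma~\ref{time} holds, and the energies $\pm\delta$ are non-resonant;
\item $a$ is holomorphic near $\overline{D_{2r}}$, with $\re a\ge a_0/2$ there;
\item in case (A), $m$ is holomorphic near $\{|E|\le\delta\}$.
\end{itemize}
Constants $C$ may depend on the steady state, on $\om$ and on $r$. Unless stated otherwise, they do not depend on the numbers $N$ and $A$ below.

\begin{lemma}\label{extract}
Let $N\ge0$ satisfy $\operatorname{dist}(N+1,2\Z)\ge\nu>0$. Let $w\in\W$, and let $|h(y)|\le A(y/r)^N$ on $(0,r)$. Then, for $0<|E|<\delta$,
\[
\int_\xi^rh(y)w(y,E)\,dy=M(E)+(\xi/r)^{N+1}R(E),
\]
where $M$ is a polynomial and
\[
\sup_{E\in\mathbb C,\,|E|\le\delta}|M|+|R|+|\xi\pa_\xi R|\le C_\nu A\|w\|_\W .
\]
\end{lemma}

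\begin{proof}
Put $\nu_j=N+1-2j$ and $h_j=hw_jy^{-2j}$. Take $M=\sum_{\nu_j>0}(2E)^j\int_0^rh_j\,dy$. Then
\[
R=r^{N+1}\sum_{\nu_j<0}(\operatorname{sgn}E)^j\xi^{-\nu_j}\int_\xi^rh_j\,dy-r^{N+1}\sum_{\nu_j>0}(\operatorname{sgn}E)^j\xi^{-\nu_j}\int_0^\xi h_j\,dy .
\]
Since $|h_j|\le Ar^{-N}y^{\nu_j-1}\sup|w_j|$, the $j$th terms of $M$ and $R$ are at most $Ar\sup|w_j|/|\nu_j|$. The $j$th term of $\xi\pa_\xi R$ is at most $2Ar\sup|w_j|$. Summing in $j$ gives the claim.
\end{proof}

We shall need solutions of
\begin{equation}\label{loc}
\pa_yu+h(y)=\frac{i\om a(y)}{v}\,u,\qquad v^2=y^2+2E,
\end{equation}
for imaginary $v$. Substitute $E=-z^2/2$, $y=z\cos s$ and $v=iz\sin s$. Equation~\eqref{loc} becomes
\[
\pa_sW+\om a(z\cos s)W=z\sin s\,h(z\cos s).
\]
With $S(s)=\int_0^sa(z\cos s')\,ds'$, its unique $2\pi$-periodic solution is
\begin{equation}\label{W}
W[h](s;z)=\frac{z}{e^{\om S(2\pi)}-1}\int_s^{s+2\pi}e^{\om(S(s')-S(s))}h(z\cos s')\sin s'\,ds' .
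\end{equation}
This makes sense for bounded $h$ whenever $\re a$ is bounded below by a positive constant on the segment $[-z,z]$. Set $\B h(z)=W[h](0;z)$. Then $W[h](\pi;z)=\B h(-z)$, and
\begin{equation}\label{Bbound}
|\B h(z)|\le C|z|\int_{-1}^1|h(\theta z)|\,d\theta .
\end{equation}

\begin{lemma}\label{local}
Let $h$ be holomorphic on $D_r$ with $|h|\le A$. There are holomorphic functions $P,Q$ on $D_r\times\{|E|<\delta\}$ such that $P+ivQ$ solves~\eqref{loc} for both choices of $v$, and
\[
|P|+|vQ|\le CA,\qquad P(z,-z^2/2)=\B h(z).
\]
\end{lemma}

\begin{proof}
Let $0<|z|<r$. For real $s$, formula~\eqref{W} gives $|W|\le CA$. Write $s=s_1+is_2$. Since $|\cos s|^2=\cos^2s_1+\sinh^2s_2$, the set $\{s:|z\cos s|<r\}$ is a simply connected neighbourhood of $\R$. So $W$ continues to a periodic holomorphic solution on this set, which depends holomorphically on $z$.

We have $|\im a(y)|\le C|y|$, and both $|\cos s|$ and $|\sin s|$ are at most $\cosh s_2$. Hence, on vertical segments,
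\[
\big|\pa_{s_2}|W|\big|\le(C|W|+A)\,|z|\cosh s_2 .
\]
The integral of $|z|\cosh s_2$ from the real axis to $s$ is $|z\sinh s_2|<r$. Gronwall's inequality gives $|W|\le CA$.

The even part of $W$ in $s$ is a holomorphic function $P$ of $y=z\cos s$. The odd part is $ivQ$, with $Q$ holomorphic in $y$. By uniqueness, $W$ is invariant under $(s,z)\mapsto(s+\pi,-z)$, so $P$ and $Q$ depend only on $(y,E)$. They are locally bounded near $\{E=0,\ y\ne0\}$. They therefore extend across $E=0$, by the theorems of Riemann and Hartogs.
\end{proof}

\section{Absence of embedded eigenvalues}\label{S3}

\subsection{Neutral fields}

Let $F\in L^\infty(\T)$ have mean zero. Relations involving $F$ are understood almost everywhere. On the orbits of energy $E$, consider
\begin{equation}\label{T}
\pa_xu^\pm+F=\pm\frac{i\om}{V}u^\pm .
\end{equation}
For $E>0$ we require $u^\pm$ to be periodic. For $E<0$ we require $u^+=u^-$ at $x_\pm(E)$, and we write $u$ for the common value. Put
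\[
G^\pm(E)=\int_{x_-}^{x_+}Fe^{\mp i\om\tau}\,dx .
\]
Integrating $\pa_x(u^\pm e^{\mp i\om\tau})=-Fe^{\mp i\om\tau}$ gives
\begin{align}
(e^{\mp i\om\tau_-}-e^{\mp i\om\tau_+})\,u^\pm(0,E)&=G^\pm&&(E>0),\label{pass}\\
2i\sin(\om T/2)\,u(x_\mp,E)&=e^{i\om\tau_\pm}G^+-e^{-i\om\tau_\pm}G^-&&(E<0).\label{trap}
\end{align}
In both cases the factor on the left has modulus $2|\sin(\om T/2)|$. So~\eqref{T} has a unique solution for each non-resonant $E$. Write
\[
u^\pm=p\pm iq,\qquad n(E)=2\eps\,m(E)/\om .
\]
Note that $n$ is integrable on $(\Em,\infty)$. We call $F$ \emph{neutral} if:
\begin{enumerate}
\item[(N1)] the right-hand sides of~\eqref{pass} and~\eqref{trap} vanish at every resonant energy;
\item[(N2)] for some constant $c$, we have $F(x)=c+\int_{-\varphi_0(x)}^\infty n(E)q(x,E)\,dE$, with an absolutely convergent integral.
\end{enumerate}

\begin{lemma}\label{eig}
If $\LL g=i\om g$, then $F_g$ is neutral. If also $F_g=0$, then $g=0$.
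\end{lemma}

\begin{proof}
For almost every $E$, the functions $u^\pm=g(x,\pm V)/m(E)$ solve~\eqref{T} with $F=F_g$. Almost every $E$ is non-resonant, so the last claim follows from uniqueness.

Along an orbit, $|u^\pm|$ varies by at most $2\|F\|_{L^1}$. Since $g\in\HH$, the function $|m(E)|\,|u^\pm(x_\pm(E),E)|^2$, for any choice of signs, is therefore locally integrable on $(\Em,0)\cup(0,\infty)$. Near a resonant energy $E_*$ we have $|\sin(\om T/2)|\le C|E-E_*|$, and $|m|\ge C^{-1}|E-E_*|$ by ($\mu2$). The right-hand sides of~\eqref{pass} and~\eqref{trap} are continuous in $E$, so they must vanish at $E_*$.

Integrating the eigenvalue equation in $v$ gives $\eps\,\pa_x\int vg\,dv=i\om F_g'$. Since $\int vg\,dv=2i\int mq\,dE$, this is (N2).
\end{proof}

Theorem~\ref{main} is thus a consequence of the following statement.

\begin{theorem}\label{core}
Under the assumptions of Theorem~\ref{main}, every neutral field is zero.
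\end{theorem}

Until the end of Section~\ref{sing}, $F$ is neutral and $\|F\|_{L^\infty}\le1$. We write $h(y)=a(y)F(X(y))$. In the coordinate $y$, equation~\eqref{T} is then~\eqref{loc} with $v=\pm V$.

\subsection{Complex energies}

For $E\in\mathbb C\setminus(-\infty,0]$, define $V$ by the principal square root. Let $T(E)=\int_0^1dx/V$, and set
\begin{equation}\label{U}
U^\pm(x,E)=\frac1{1-e^{\mp i\om T(E)}}\int_x^{x+1}F(x')\exp\Big(\mp i\om\int_x^{x'}\frac{dx''}V\Big)dx' .
\end{equation}
This is the periodic solution of~\eqref{T}. It equals $u^\pm$ at non-resonant $E>0$.

\begin{lemma}\label{cplx}
The functions $U^\pm(x,\cdot)$ are holomorphic on $\mathbb C\setminus(-\infty,0]$. They are bounded for large $|E|$ and near $\Em$, and $|U^\pm|\le C/|\arg E|$ near $0$. They extend continuously to $(-\infty,0)\setminus\{\Em\}$ from each side. Their boundary values are the unique periodic solutions of~\eqref{T} with $V=V(\cdot,E\pm i0)$.
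\end{lemma}

\begin{proof}
For non-real $E$, the function $\im(1/V)$ has one sign. Hence
\[
|U^\pm|\le\big(1-e^{-\om|\im T|}\big)^{-1}.
\]
The zeros of the denominator in~\eqref{U} are therefore real. They are simple because $T'<0$, and they are cancelled by (N1).

For large $|E|$, the denominator has modulus at least $C^{-1}|E|^{-1/2}$. The integral is $O(|E|^{-1/2})$, because $\int F=0$.

Near any negative energy, a neighbourhood of $x=0$ contributes a fixed positive amount to $|\im T|$. Moreover, $E\mapsto1/V\in L^1(\T)$ is continuous up to $(-\infty,0)\setminus\{\Em\}$ from each side. This gives the boundary values, their uniqueness, and the bound near $\Em$.

Finally, let $E$ be small. On the interval $y^2\le|E|$ we have $|V|^2\le3|E|$ and $|\arg V|\ge\frac14|\arg E|$. Hence $|\im T|\ge C^{-1}|\arg E|$.
\end{proof}

\begin{proposition}\label{liou}
Suppose that for some $r_1\in(0,r)$,
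\begin{equation}\label{match}
u(x_\mp(E),E)=\B h(\pm\xi)\qquad\text{for all non-resonant }E<0\text{ with }\xi<r_1 .
\end{equation}
Suppose also that the two functions $\xi\mapsto W[h](\pm\frac\pi2;\xi)$ on $(0,r_1)$ extend to real-analytic functions on $(0,Y)$. Then $F=0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Matching.} Let $E$ be as in~\eqref{match}. Parametrise the forbidden interval $|y|\le\xi$ by $y=\xi\cos s$, $0\le s\le\pi$. There $V(y,E+i0)=i\xi\sin s$.

Consider the function that equals $u^\pm$ on $[x_-,x_+]$ and $W[h](\pm s;\xi)$ on the forbidden interval. By~\eqref{match} it is continuous. It is therefore the periodic solution $U^\pm(\cdot,E+i0)$. The same argument applies to $E-i0$, where $V$ has the opposite sign on the forbidden interval. At $x=0$ we obtain
\[
U^\pm(0,E+i0)=W[h](\pm\tfrac\pi2;\xi)=U^\mp(0,E-i0).
\]
A holomorphic function whose continuous boundary values vanish on an interval is zero. So these identities persist for all $E\in(\Em,0)$, with the middle term replaced by its analytic extension.

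\emph{Step 2. Removing the cut.} Let $E\in(\Em,0)$. On the forbidden interval, $U^\pm(\cdot,E+i0)$ and $U^\mp(\cdot,E-i0)$ solve the same equation and agree at $0$. They therefore coincide there. Thus $p=\frac12(U^++U^-)$ has no jump across the cut when $x$ lies in the closed forbidden interval.

On $[x_-,x_+]$ the jump of $p$ has the form $c_+e^{i\om\tau}+c_-e^{-i\om\tau}$, and it vanishes at both ends. It is therefore zero if $E$ is non-resonant, and by continuity it is zero for all $E\in(\Em,0)$. For $E<\Em$, crossing the axis only exchanges $U^+$ and $U^-$. Hence $p(x,\cdot)$ is holomorphic on $\mathbb C\setminus\{\Em,0\}$.

\emph{Step 3. Liouville's theorem.} By Lemma~\ref{cplx}, the singularity at $\Em$ is removable. Let $\sum c_jE^j$ be the Laurent series of $p(x,\cdot)$ at $0$. On a small circle $|E|=\varrho$ we have $|(E/\varrho-1)p|\le C$. Hence $c_{-j-1}/\varrho-c_{-j}=O(\varrho^j)$ for $j\ge0$. Letting $\varrho\to0$ gives $c_{-j-1}=0$.

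So $p(x,\cdot)$ is entire and bounded, and $p$ does not depend on $E$. For $E>0$, equation~\eqref{T} reads
\begin{equation}\label{pq}
\pa_xp+F=-\om q/V,\qquad\pa_xq=\om p/V .
\end{equation}
The function $b=\pa_xp+F$ is independent of $E$. It satisfies $2(E+\varphi_0)b'+\varphi_0'b+\om^2p=0$ for all $E>0$, so $b'=0$. Since $b$ has mean zero, $b=0$. Then $p=0$, and so $F=0$.
\end{proof}

\subsection{Gaining one order}

Let $N\ge0$ and $A\ge1$. A \emph{splitting of order $N$ and size $A$} of a function on $(-r,r)$ is a decomposition $h_1+h_2$ in which $h_1$ is holomorphic on $D_r$ and
\[
\sup_{D_r}|h_1|\le A,\qquad|h_2(y)|\le A|y/r|^N\quad(-r<y<r).
\]
It is also a splitting of every lower order. Given a splitting of $h$, let $P,Q$ be the functions that Lemma~\ref{local} assigns to $h_1$. For $|y|<r$ and $|E|<\delta$ put
\[
u_1^\pm=P\pm iVQ,\qquad u_2^\pm=u^\pm-u_1^\pm .
\]
In this subsection $N\in\{0,\frac12,\frac32,\frac52,\dots\}$, so Lemma~\ref{extract} applies with $\nu=\frac12$.

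\begin{lemma}\label{transport}
For a splitting of $h$ of order $N$ and size $A$, and all non-resonant $E$ with $0<|E|<\delta$,
\[
|u_2^\pm(x_-(E),E)|+|u_2^\pm(x_+(E),E)|\le CA(\xi/r)^{N+1}.
\]
\end{lemma}

\begin{proof}
Formulas~\eqref{pass} and~\eqref{trap} hold for $u_2$ if $G^\pm$ is replaced by
\[
G_2^\pm=G^\pm-u_1^\pm(x_-,E)e^{\mp i\om\tau_-}+u_1^\pm(x_+,E)e^{\mp i\om\tau_+}.
\]
The new right-hand sides still vanish at resonant energies, because they differ from the old ones by multiples of $\sin(\om T/2)$. Put $\xi_0=\xi$ for $E<0$ and $\xi_0=0$ for $E>0$. The equation for $u_1$ gives
\begin{equation}\label{G2}
G_2^\pm=H^\pm(E)+\int_{\xi_0<|y|<r}h_2\,e^{\mp i\om\tau}\,dy,
\end{equation}
where
\[
H^\pm=\int_{X(r)}^{1+X(-r)}Fe^{\mp i\om\tau}dx-(u_1^\pm e^{\mp i\om\tau})\big|_{y=r}+(u_1^\pm e^{\mp i\om\tau})\big|_{y=-r}.
\]
The values at $y=\pm r$ exist as limits by~\eqref{loc}, locally uniformly in complex $|E|<\delta$. On the interval of integration in $H^\pm$ we have $|V|^2\ge2\varphi_0-r^2$, and $(2\varphi_0-r^2)^{-1/2}$ is integrable there. So $H^\pm$ is holomorphic on $|E|<\delta$ and bounded by $CA$. It is the same function for both signs of $E$.

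Apply Lemmas~\ref{time}(b) and~\ref{extract} to the part $\xi<|y|<r$ of the integral in~\eqref{G2}. For $E>0$ there remains the part $|y|<\xi$, which is at most $2Ar(\xi/r)^{N+1}/(N+1)$. After division by $(\xi/r)^{N+1}$, its $\xi\pa_\xi$-derivative is at most $CA$, by Lemma~\ref{time}(a). Altogether,
\[
G_2^\pm=M^\pm(E)+(\xi/r)^{N+1}R^\pm(E),\qquad|M^\pm|+|R^\pm|+|\xi\pa_\xi R^\pm|\le CA,
\]
with $M^\pm$ holomorphic on $|E|<\delta$.

Now $G_2^\pm$ vanishes at the positive resonant energies, and these accumulate at $0$. Hence $M^\pm$ vanishes at $0$ to order at least $j=\lceil(N+1)/2\rceil$. By the maximum principle, $M^\pm=(E/\delta)^j\widetilde M^\pm$ with $|\widetilde M^\pm|\le CA$. Since $0\le2j-N-1\le2$, Cauchy's estimate shows that $(\xi/r)^{-N-1}G_2^\pm$ is bounded by $CA$, and that its $\xi\pa_\xi$-derivative is bounded by $CA/(1-\xi/r)$.

By Lemma~\ref{time}(a), the same bounds hold for the right-hand sides of~\eqref{pass} and~\eqref{trap} for $u_2$, divided by $(\xi/r)^{N+1}$. Let $d$ be the distance from $\log\xi$ to the set of values of $\log\xi$ at resonant energies in $(-\delta,\delta)$ of the same sign as $E$. These energies stay away from $\pm\delta$. So the right-hand sides are at most $CA(\xi/r)^{N+1}\min\{1,d\}$. On the other hand, $|\sin(\om T/2)|\ge C^{-1}\min\{1,d\}$, because $|\xi\pa_\xi T|\ge a_0$ and $\pm\delta$ are non-resonant. Dividing proves the lemma.
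\end{proof}

Take $N=0$ and $h_1=0$. Together with Lemma~\ref{cplx}, the lemma shows that $U^\pm(0,E)$ is bounded on $(0,\infty)$.

The contribution of $u_1$ to (N2) is
\[
J[h_1](y)=\int_{-y^2/2}^\delta n(E)\,V\,Q(y,E)\,dE .
\]

\begin{proposition}\label{gain}
If $h=h_1+h_2$ is a splitting of order $N$ and size $A$, then $h-aJ[h_1]$ has a splitting of order $N+1$ and size $CA$.
\end{proposition}

\begin{proof}
For $E\ge\delta$, define
\[
u_1^\pm(y,E)=e^{\pm i\om\tau_0(y,E)}\Big(U^\pm(0,E)-\int_0^yh_1e^{\mp i\om\tau_0}\,dy'\Big),\qquad u_2^\pm=u^\pm-u_1^\pm .
\]
Here $\tau_0(\cdot,E)$ is holomorphic on $D_r$ and bounded uniformly in $E\ge\delta$. So $\int_\delta^\infty nu_1^\pm\,dE$ is holomorphic on $D_r$ and bounded by $CA$. By (N2), it remains to split $\int nu_2^\pm\,dE$.

For $-y^2/2<E<0$, Lemma~\ref{transport} and~\eqref{loc} give $|u_2^\pm(y,E)|\le CA|y/r|^{N+1}$. For $E>0$ we have
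\[
u_2^\pm(y,E)=u_2^\pm(0,E)e^{\pm i\om\tau_0(y,E)}+O(A|y/r|^{N+1}),
\]
and $u_2^\pm(0,E)=0$ for $E\ge\delta$. Since $n$ is integrable, only the term
\[
\int_0^\delta n(E)u_2^\pm(0,E)e^{\pm i\om\tau_0(y,E)}\,dE
\]
is left.

In the notation of Lemma~\ref{time}(c), let $\mathcal T(y,\xi)=\sum_{j\le N+1}\lambda_j^\pm(\xi)(y/\xi)^j$. For $y\in D_r$ we have $(\xi/r)^{N+1}|\mathcal T|\le C$. For real $y$ we have
\[
(\xi/r)^{N+1}\,|e^{\pm i\om\tau_0}-\mathcal T|\le C|y/r|^{N+1}.
\]
If $|y|\le\xi$, this follows by summing the tail of the series. If $|y|>\xi$, estimate the two terms separately, using $|e^{\pm i\om\tau_0}|=1$. By Lemma~\ref{transport}, $|u_2^\pm(0,E)|\le CA(\xi/r)^{N+1}$. Replacing $e^{\pm i\om\tau_0}$ by $\mathcal T$ therefore gives a polynomial bounded by $CA$ on $D_r$, with an error $O(A|y/r|^{N+1})$.
\end{proof}

The substitution $E=E_\theta:=\theta\delta-(1-\theta)y^2/2$ gives
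\begin{equation}\label{J}
J[h_1](y)=\tfrac12(r^2+y^2)\int_0^1n(E_\theta)\sqrt{\theta(r^2+y^2)}\;Q(y,E_\theta)\,d\theta .
\end{equation}
For $y\in D_r$ and $\theta<1$ we have $|E_\theta|<\delta$. So if $n$ is holomorphic and bounded on $|E|<\delta$, then $J[h_1]$ is holomorphic on $D_r$ and bounded by $CA$.

\subsection{Analytic waves}

\begin{proof}[Proof of Theorem~\ref{core} in case {\rm(A)}]
\emph{Step 1. The matching condition.} Start from the splitting $h=0+h$ of order $0$. Proposition~\ref{gain} and~\eqref{J} give a constant $K>1$ and, for every half-integer $N$, a splitting of order $N$ and size $CK^N$. At the turning points, $u_1$ equals $\B h_1(\pm\xi)$. Lemma~\ref{transport} and~\eqref{Bbound} therefore give
\[
|u(x_\mp,E)-\B h(\pm\xi)|\le CK^N(\xi/r)^{N+1}.
\]
Letting $N\to\infty$ proves~\eqref{match} with $r_1=r/K$.

\emph{Step 2. A Volterra equation.} Let $0<|y|<r_1$. For $E>0$,
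\[
u^\pm(y,E)=U^\pm(0,E)e^{\pm i\om\tau_0(y,E)}-y\int_0^1h(\theta'y)e^{\pm i\om(\tau_0(y,E)-\tau_0(\theta'y,E))}\,d\theta' .
\]
For $E=-\theta^2y^2/2$ with $0<\theta<1$, condition~\eqref{match} gives
\[
u^\pm(y,E)=\B h(\theta y)e^{\pm i\om\tau_1(\theta)}-y\int_\theta^1h(\theta'y)e^{\pm i\om\tau_1(\theta')}\,d\theta',
\qquad\tau_1(\theta')=\operatorname{sgn}(y)\int_{\theta'}^1\frac{a(\theta''y)\,d\theta''}{\sqrt{\theta''^2-\theta^2}} .
\]
Insert both formulas in (N2), using $\theta$ as the variable of integration for $E<0$. The result is an equation $h=h_0+\mathcal Vh$ on $0<|y|<r_1$. Here $h_0$ collects $c$ and the terms with $U^\pm(0,E)$, and $\mathcal V$ is linear.

Fix $Y_1\in(r,Y)$ and let
\[
\Sigma=\{0<|y|<Y_1:\ |\arg y|<\vartheta\ \text{ or }\ |\arg(-y)|<\vartheta\}.
\]
Take $\vartheta<\pi/4$ so small that $a(y)$ and $n(-y^2/2)$ are holomorphic near $\overline\Sigma$, with $\re a>0$ there. All the formulas above make sense on $\Sigma$, with $\operatorname{sgn}(y)$ read as $\operatorname{sgn}(\re y)$.

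The exponentials are uniformly bounded on $\Sigma$. Indeed, $\im\tau_1$ is bounded because $|\im a(\theta''y)|\le C\theta''$. Also $\tau_0-a_0\operatorname{arsinh}(y/\xi)$ is bounded, because $|a-a_0|\le C|y|$ and $|V|\ge|y|$. Finally $|\im\operatorname{arsinh}|\le\pi/2$.

Hence $h_0$ is bounded and holomorphic on $\Sigma$, and $\mathcal V$ preserves this class of functions. By~\eqref{Bbound},
\[
|\mathcal Vh(y)|\le C|y|\int_{-1}^1|h(\theta y)|\,d\theta,\qquad\text{so}\qquad|\mathcal V^kh(y)|\le\frac{(2C|y|)^k}{k!}\sup|h| .
\]
Thus $\tilde h=\sum_k\mathcal V^kh_0$ is bounded and holomorphic on $\Sigma$. The same estimate on the real line shows that $\tilde h=h$ on $0<|y|<r_1$.

By~\eqref{W}, the function $W[\tilde h](\pm\frac\pi2;z)$ is holomorphic on $\Sigma$. Since $Y_1<Y$ is arbitrary, Proposition~\ref{liou} applies and gives $F=0$.
\end{proof}

\subsection{Singular waves}\label{sing}

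Assume (S). For an integer $k\ge0$ put $\sigma=k+2\gamma+3$ and
\[
\Lambda_k(y)=\begin{cases}y^k|y|^{2\gamma+3},&\cos\pi\gamma\ne0,\\ y^k|y|^{2\gamma+3}\log|y|,&\cos\pi\gamma=0.\end{cases}
\]
In the next two lemmas constants may depend on all the data, and $\eta'$ denotes a small positive number.

\begin{lemma}\label{S1}
Let $h_1$ be bounded and holomorphic on $D_r$, with $h_1=\alpha y^k+O(y^{k+1})$ and $\alpha\neq0$. Then there is $\alpha'\ne0$ such that, as $y\to0$,
\[
J[h_1]=\text{polynomial}+\alpha'\Lambda_k+O(|y|^{\sigma+\eta'}).
\]
\end{lemma}

\begin{proof}
Give $y$ weight $1$ and $E$ weight $2$. Expanding~\eqref{W} in powers of $z$ shows that $Q=\alpha Q_k+(\text{terms of weight}>k)$. Here $Q_k$ is the polynomial of weight $k$ that corresponds to $a\equiv a_0$ and $h=y^k$.

\emph{Step 1. Error terms.} By~\eqref{J}, the polynomial part of $n$ contributes a holomorphic function. Now let $\tilde n=O(|E|^\beta)$ with $\beta>-1$, and let $\widetilde Q$ be $Q$ or $Q-\alpha Q_k$, with lowest weight at least $l$. We claim that
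\[
\int_{-y^2/2}^\delta\tilde n\,V\widetilde Q\,dE=\text{polynomial}+O(|y|^{\sigma'})\qquad\text{for }0<\sigma'<l+2\beta+3 .
\]
The range $\xi\le4|y|$ contributes $O(|y|^{l+2\beta+3})$. For $E>0$, the function $V\widetilde Q$ is holomorphic in $|y|\le\xi/2$ and is $O(\xi^{l+1})$ there. Consider its Taylor polynomial in $y$ of degree less than $\sigma'$. The remainder for $\xi>4|y|$, and the polynomial itself for $\xi\le4|y|$, are both $O(\xi^{l+1-\sigma'}|y|^{\sigma'})$. This bound and the Taylor coefficients are integrable against $\xi^{2\beta}\,dE$, which proves the claim.

Apply the claim to the remainder in (S) together with $Q$, and to $E^\gamma\mathbf 1_{\{E>0\}}$ together with $Q-\alpha Q_k$. What is left is a non-zero multiple of $\int_0^\delta E^\gamma VQ_k\,dE$.

\emph{Step 2. The main term.} Let $\beta=\gamma+j$ with $j\in\mathbb N_0$, and suppose $\cos\pi\gamma\ne0$. For $\re s<-\beta-1$,
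\[
\int_0^\infty E^\beta(y^2+2E)^s\,dE=2^{-\beta-1}|y|^{2\beta+2s+2}B(\beta+1,-\beta-s-1),
\]
and the integral over $(\delta,\infty)$ is a power series in $y^2$. Continue in $s$ to $s=\frac12$. The reflection formula gives $B(\beta+1,-\beta-\frac32)=-B(\beta+1,\frac32)/\cos\pi\beta$. Summing over the monomials of $Q_k$, we obtain
\[
\int_0^\delta E^\gamma VQ_k\,dE=\text{power series}-\frac{y^k|y|^{2\gamma+3}}{\cos\pi\gamma}\int_{-1/2}^0|E|^\gamma(VQ_k)(1,E)\,dE .
\]
If $\cos\pi\gamma=0$, pass to the limit in $\gamma$. The pole cancels against a pole of one coefficient of the series, and $-1/\cos\pi\gamma$ is replaced by $2\log|y|/(\pi\sin\pi\gamma)$.

\emph{Step 3. The last integral is not zero.} Let $(P_k,Q_k)$ be the solution for $a\equiv a_0$ and $h=y^k$. For $E<0$ put $y=\xi\cosh s$ and $\psi=P_k+y^{k+1}/(k+1)$. By~\eqref{loc},
\[
\pa_s\psi=-\kappa VQ_k,\qquad\pa_s^2\psi+\kappa^2\psi=\frac{\kappa^2\xi^{k+1}}{k+1}\cosh^{k+1}s .
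\]
Write $\cosh^{k+1}s=\sum_jd_j\cosh js$, where all $d_j\ge0$. Since $\psi$ is a polynomial in $\cosh s$, it is a positive multiple of $\sum_jd_j(j^2+\kappa^2)^{-1}\cosh js$. Hence $VQ_k<0$ for $s>0$.
\end{proof}

\begin{lemma}\label{S2lem}
A neutral field cannot satisfy $h=\text{polynomial}+\alpha\Lambda_k+O(|y|^{\sigma+\eta'})$ as $y\to0$ with $\alpha\ne0$.
\end{lemma}

\begin{proof}
Let $h_1$ be the polynomial and $h_2=h-h_1$. We may assume that $\eta'<1$ and $\sigma+\eta'+1\notin2\Z$. We use~\eqref{G2} for $E>0$, and suppose first that $\cos\pi\gamma\ne0$.

In the integral in~\eqref{G2}, replace $h_2$ by $\alpha\Lambda_k$. Replace $e^{-i\om\tau}$ by $e^{-i\beta_-}(y+V)^{-i\kappa}$ for $y>0$, and by $e^{-i\beta_+}(|y|+V)^{i\kappa}$ for $y<0$. By Lemma~\ref{time}(b), and Lemma~\ref{extract} with $N=\sigma+\eta'$, this changes the integral by a polynomial in $E$ plus $O(\xi^{\sigma+1+\eta'})$.

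Next, for real $\kappa\ne0$,
\begin{equation}\label{model}
\int_0^ry^\sigma(y+V)^{-i\kappa}\,dy=b(\sigma,\kappa)\,\xi^{\sigma+1-i\kappa}+(\text{holomorphic in }|E|<\delta),
\end{equation}
where, with $\chi=\frac12(i\kappa-\sigma-1)$,
\[
b(\sigma,\kappa)=\frac{i\kappa\,\Gamma(\sigma+1)\Gamma(\chi)}{2^{\sigma+2}\,\Gamma(\chi+\sigma+2)}=\frac{i\kappa\,\Gamma(\sigma+1)|\Gamma(\chi)|^2}{2^{\sigma+2}\pi}\,\sin\pi\bar\chi .
\]
To see this, take $\kappa$ complex with $\re(i\kappa)>\sigma+1$. The substitution $y=\xi\sinh s$ turns the integral over $(0,\infty)$ into a Beta integral. The integral over $(r,\infty)$ is a power series in $E$. Continuation in $\kappa$ gives~\eqref{model}, and the second form of $b$ is the reflection formula.

Up to a sign, $\sin\pi\bar\chi-(-1)^k\sin\pi\chi$ equals $2i\cos\pi\gamma\,\sinh(\pi\kappa/2)$ for even $k$, and $2\cos\pi\gamma\,\cosh(\pi\kappa/2)$ for odd $k$. Therefore
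\begin{equation}\label{bsum}
b(\sigma,\kappa)+(-1)^kb(\sigma,-\kappa)=d(\gamma)\cos\pi\gamma,
\end{equation}
where $d$ is smooth and never zero. We have shown that
\begin{equation}\label{G2sing}
G_2^+=M(E)+\alpha\xi^{\sigma+1}\Big[b(\sigma,\kappa)e^{-i(\beta_-+\kappa\log\xi)}+(-1)^kb(\sigma,-\kappa)e^{-i(\beta_+-\kappa\log\xi)}\Big]+O(\xi^{\sigma+1+\eta'}),
\end{equation}
with $M$ holomorphic near $0$. If $\cos\pi\gamma=0$, we differentiate~\eqref{model} in $\sigma$. Then~\eqref{G2sing} holds with the middle term replaced by its $\sigma$-derivative.

Let $E_\ell>0$ satisfy $\om T(E_\ell)=2\pi\ell$, and let $\xi_\ell=\sqrt{2E_\ell}$. By Lemma~\ref{time}(b), $\om\tau_\pm=\beta_\pm\mp\kappa\log\xi+O(\xi)$. So at $E_\ell$, both exponentials in~\eqref{G2sing} equal
\[
(-1)^\ell e^{-i(\beta_++\beta_-)/2}+O(\xi_\ell).
\]
Now $G_2^+(E_\ell)=0$, and the zeros of $\cos\pi\gamma$ are simple. In both cases~\eqref{bsum} therefore gives
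\[
M(E_\ell)=(-1)^\ell\xi_\ell^{\sigma+1}(d'+o(1)),\qquad d'\ne0 .
\]
This is impossible. For a non-zero holomorphic function, $M(E)/|M(E)|$ has a limit as $E\to0^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core} in case {\rm(S)}]
If $h=O(|y|^N)$, we can apply Proposition~\ref{gain} with $h_1=0$ and $J[h_1]=0$. It shows that $h$ is holomorphic up to $O(|y|^{N+1})$. By induction there are two possibilities.

\emph{Case 1: $h=\alpha y^k+O(|y|^{k+1/2})$ with $\alpha\ne0$.} In any splitting of half-integer order $N>k$ we have $h_1=\alpha y^k+O(y^{k+1})$. Proposition~\ref{gain} and Lemma~\ref{S1} give
\[
h=\text{polynomial}+a_0\alpha'\Lambda_k+O(|y|^{\sigma+\eta'})+O(|y|^{N+1}).
\]
If $N+1\le\sigma$, this is a splitting of order $N+1$; note that $\sigma$ is an integer when $\Lambda_k$ contains a logarithm. After finitely many steps $N+1>\sigma$, which contradicts Lemma~\ref{S2lem}.

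\emph{Case 2: $h=O(|y|^N)$ for every $N$.} Let $A_N$ be the least size of the splitting $h=0+h$ of order $N$. Proposition~\ref{gain} gives a splitting $h=h_1'+h_2'$ of order $N+1$ and size $CA_N$. Here $h_1'=O(|y|^{N+1})$, so $|h_1'|\le CA_N|y/r|^{N+1}$ by the Schwarz lemma. Hence $A_{N+1}\le2CA_N$, and $A_N\le CK^N$ for some $K>1$.

Let $N\to\infty$, and put $r_1=r/K$. We find that $h=0$ on $|y|<r_1$. By Lemma~\ref{transport}, also $u(x_\pm(E),E)=0$ for non-resonant $E<0$ with $\xi<r_1$. So Proposition~\ref{liou} applies, with $W[h]=0$, and gives $F=0$.
\end{proof}

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\LL g=i\om g$ with $\om\in\R\setminus\{0\}$. After complex conjugation we may assume $\om>0$. By Lemma~\ref{eig} and Theorem~\ref{core} we have $F_g=0$, and then $g=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
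Orthogonality and spectral measures refer to $(\cdot,\cdot)_L$. Let $w=mvG$, where $G\in L^\infty(\T)$ has mean zero. By Lemma~\ref{LAP} below, the singular part of the spectral measure of $w$ is carried by a countable set. So $w$ is orthogonal to the singular continuous subspace $\HH_{\rm sc}$ of $\LL$.

Let $f\in\HH_{\rm sc}$ and $f(t)=e^{-t\LL}f$. Since $F_w=0$, we have
\[
0=(f(t),w)_L=-\iint vf(t)\,\overline G\,dx\,dv\qquad\text{for all such }G .
\]
So $\int vf(t)\,dv$ does not depend on $x$. By the continuity equation, $F_{f(t)}$ does not depend on $t$. The time averages of $f(t)$ tend to $0$ by the mean ergodic theorem, so $F_{f(t)}=0$.

Hence $f(t)=e^{-t\D}f$, and $f$ has the same spectral measure for $\LL$ as for $\D$. Fourier series along the orbits turn $\D$ into a direct sum of operators of multiplication by $2\pi i\ell/T(E)$, $\ell\in\Z$. By ($\varphi2$) these have no singular continuous spectrum. So $f=0$.

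Together with Theorem~\ref{main}, this shows that the spectrum of $\LL$ on $(\ker\LL)^\perp=\rD$ is absolutely continuous. By the Riemann--Lebesgue lemma, $e^{-t\LL}f_{\rm in}\to\Pi f_{\rm in}$ weakly. The compactness of $f\mapsto F_f\in C(\T)$ finishes the proof.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{time}}\label{AA}

We treat the side $y>0$; the other side is symmetric.

(a) For $E>0$ we have $\xi\pa_\xi\tau=-\xi^2\int_{x_0}^xV^{-3}dx'$. Rescaling $y$ by $\xi$ shows that $\xi^2\int_0^1V^{-3}dx$ and $\xi^4\int_0^1V^{-5}dx$ are bounded. It also shows that $\xi\pa_\xi\tau_-\to a_0\int_0^\infty(1+y^2)^{-3/2}dy=a_0$ as $\xi\to0$.

For $E<0$ and $\xi\le y\le y_1<Y$,
\begin{equation}\label{cosh}
\tau(X(y),E)=\tau(X(y_1),E)-\int_{\arcosh(y/\xi)}^{\arcosh(y_1/\xi)}a(\xi\cosh s)\,ds .
\end{equation}
The first term on the right is smooth in $E$ for $\xi<y_1$. Fix a small $y_1$ and take $y=\xi$. Then
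\[
\xi\pa_\xi\tau_-=O(\xi^2)+\frac{y_1a(y_1)}{\sqrt{y_1^2-\xi^2}}-\int_\xi^{y_1}\frac{ya'(y)\,dy}{\sqrt{y^2-\xi^2}}\longrightarrow a_0 .
\]
The last integral has the same form as the one in~\eqref{cosh}, with $ya'$ in place of $a$. So $(\xi\pa_\xi)^2\tau_-$ is bounded. Finally, $-\xi\pa_\xi T$ tends to $2a_0$ as $E\to0^+$, and to $4a_0$ as $E\to0^-$.

(b) Let $c_j=\binom{-1/2}{j}$, so that $|c_j|\le j^{-1/2}$ for $j\ge1$. For $\xi\le y\le r$,
\begin{align*}
\tau(X(y),E)&=-\sum_{j\ge0}c_j(2E)^j\int_{X(y)}^{x_0}(2\varphi_0)^{-j-1/2}\,dx,\\
\log\frac{y+V}{2y}&=-\sum_{j\ge1}c_j(2E)^j\int_y^\infty y'^{-2j-1}\,dy' .
\end{align*}
The coefficients of $(2E/y^2)^j$ in the second series are $O(j^{-3/2})$. For $j\ge1$, the $j$th integral in the first series differs from $a_0$ times the one in the second by at most
\[
\int_y^{2r}|a-a_0|\,y'^{-2j-1}\,dy'+C(2r)^{-2j}\le Cj^{-1}y^{1-2j}.
\]
The term $j=0$ satisfies $\om\tau(X(y),0)=\beta_-+\kappa\log2y+O(y)$ for some real $\beta_-$. This proves membership in $y\W$.

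For $E>0$, the $y$-derivative of $\om\tau-\kappa\log(y+V)$ is $\om(a-a_0)/V=O(1)$. This gives the bound for $y\le\xi$. The last claim holds because $\W$ is a Banach algebra and $|y^{i\kappa}|=1$.

(c) With $\theta=y/\xi$ we have $\tau_0=\int_0^\theta a(\xi\theta')(1+\theta'^2)^{-1/2}d\theta'$. Let $\hat a$ be the Taylor series of $a$ with its coefficients replaced by their moduli. As a power series in $\theta$, the function $\tau_0$ is majorised by $\int_0^\theta\hat a(r\theta')(1-\theta'^2)^{-1/2}d\theta'$. This majorant does not depend on $\xi$ and is finite at $\theta=1$. Exponentiating gives the claim.\qed

\section{Limiting absorption}\label{AB}

We use two classical facts.
\begin{itemize}
\item The Cauchy transform of a $C^{1/2}$ function supported in an interval of bounded length is H\"older continuous on each closed half-plane. Its norm is controlled by the $C^{1/2}$ norm, and its boundary values are given by Plemelj's formula~\cite{Mu}.
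\item If the Borel transform of a finite positive measure is bounded on a half-disc above an interval, then the measure is absolutely continuous on that interval~\cite[Section XIII.6]{RS}.
\end{itemize}

\begin{lemma}\label{LAP}
Make the assumptions of Corollary~\ref{cor}. There is a countable set outside which the spectral measure of every $w=mvG$, with $G\in L^\infty(\T)$ of mean zero, is absolutely continuous.
\end{lemma}

\begin{proof}
Let $\Theta$ be the set of numbers $2\pi\ell/T_*$, where $\ell\in\mathbb N$ and $T_*$ is a critical value of $T$ or its limit at $\Em$. This set is countable by ($\varphi2$). By complex conjugation, it suffices to work near a fixed $\om\in(0,\infty)\setminus\Theta$.

\emph{Step 1. The kernel.} Replace $\om$ in~\eqref{T} by $\zeta$, where $\im\zeta>0$. For $E<0$, extend $\tau$ to $[0,1]$ by the constants $\tau_\pm$ outside $[x_-,x_+]$. Let $\tau_<$ and $\tau_>$ be the smaller and the larger of $\tau(x,E)$ and $\tau(x',E)$. Then
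\[
q(x,E)=\int_0^1\frac{\NN(x,x',E,\zeta)}{\sin(\zeta T/2)}F(x')\,dx',\qquad
\NN=\begin{cases}-\frac12\cos\zeta\big(\frac T2-\tau_>+\tau_<\big),&E>0,\\[2pt]
\sin\zeta(\tau_<-\tau_-)\,\sin\zeta(\tau_+-\tau_>),&E<0.\end{cases}
\]
The first line follows from~\eqref{U}. For the second, note that~\eqref{pq} gives $\pa_\tau^2q+\zeta^2q=-\zeta VF$, with $q=0$ at the turning points.

Let $L^2_0$ be the space of mean-zero functions in $L^2(\T)$. Define $K(\zeta)F$ as the projection onto $L^2_0$ of $2\eps\zeta^{-1}\int mq\,dE$. We claim that
\[
\int\frac{m\,\NN}{\sin(\zeta T/2)}\,dE
\]
is bounded and continuous in $\zeta$ on a closed half-disc $\{|\zeta-\om|\le\varrho,\ \im\zeta\ge0\}$, uniformly in $x$ and $x'$.

We use a partition of unity in $E$. Since $\om\notin\Theta$, there are only finitely many resonant energies with $|E|\ge\delta$. They stay away from $\Em$, and $T'\ne0$ at each of them. Away from them and from $E=0$, the integrand is $O(|m|(1+\sqrt{|E|}))$, which is integrable.

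Near each of these resonant energies, and on each shell $|E|\approx2^{-j}$, take $T$ as the variable of integration. The extended function $\tau(x,E)$ is $C^{1/2}$ in $\log|E|$ on these sets, uniformly in $x$ and $j$. For $E>0$ this follows from Lemma~\ref{time}(a) and smoothness away from $E=0$. For $E<0$ it follows from~\eqref{cosh}, because $s\mapsto\arcosh\max\{1,e^s\}$ is uniformly $C^{1/2}$ on unit intervals.

On the $j$th shell we have $T=O(j)$, and $T$ ranges over an interval of bounded length. By ($\mu1$) and Lemma~\ref{time}(a), the localised numerator $m\NN\,dE/dT$ has $C^{1/2}$ norm $O(2^{-j/2}e^{C\varrho j})$. It depends smoothly on $\zeta$. The poles $T=2\pi\ell/\zeta$ are simple and lie in the closed lower half-plane. The first classical fact applies to each piece, and the bounds are summable if $\varrho$ is small. This proves the claim.

So $K(\zeta)$ is compact on $L^2_0$, maps $L^2_0$ into $L^\infty$, and is norm continuous on the half-disc.

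\emph{Step 2. Injectivity.} Suppose that $F=K(\om+i0)F$. Then $F$ is bounded. For real $\zeta$ the kernel $\NN$ is real and symmetric. At a resonant energy with $\om T=2\pi\ell$,
\[
-(-1)^\ell\langle\NN F,F\rangle=\begin{cases}\frac14(|G^+|^2+|G^-|^2),&E>0,\\[2pt]
\big|\int_{x_-}^{x_+}F\sin\om(\tau-\tau_-)\,dx\big|^2,&E<0.\end{cases}
\]
By Plemelj's formula, $0=\im\langle K(\om+i0)F,F\rangle$ is a positive multiple of the sum of these quantities over all resonant energies, with weights $m/|T'|<0$. So each of them vanishes, which is (N1).

It follows that $\NN F=0$ at every resonant energy. By the H\"older bounds of Step 1, the integral defining $K(\om+i0)F$ then converges absolutely, and (N2) holds. Theorem~\ref{core} gives $F=0$. By the Fredholm alternative, $(1-K(\zeta))^{-1}$ exists and is bounded on a smaller half-disc.

\emph{Step 3. The resolvent.} Let $g=(\LL-i\zeta)^{-1}w$, with $\im\zeta>0$. Then $g/m$ solves~\eqref{T} with frequency $\zeta$ and source $F_g-G$. As in Lemma~\ref{eig}, the function $\eps\int vg\,dv-i\zeta F_g$ is constant. Hence $F_g=K(\zeta)(F_g-G)$, that is,
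\[
F_g=G-(1-K(\zeta))^{-1}G .
\]
Therefore
\[
(g,w)_L=-\iint vg\,\overline G\,dx\,dv=-\frac{i\zeta}\eps\int_\T F_g\overline G\,dx
\]
is bounded on the half-disc. The second classical fact completes the proof.
\end{proof}

\end{document}
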